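# Tame families of congruences and the Bloch–Kato conjecture for GL(n) × GL(m)

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction · 2. Conventions · 3. Setup: definite unitary groups · 4. Auxiliary primes · 5. Tame families · 6. Selmer modules · 7. Congruences · 8. The period map · 9. An equation for the Selmer locus · 10. Proof of the main theorem and applications

## 1. Introduction

### 1.1. Overview

Bloch and Kato predict that the Selmer group $H^1_f(F,V)$ of a geometric $p$-adic representation vanishes if $L(V^*(1),s)$ is finite and non-zero at $s=0$. For a non-central critical twist of a Rankin–Selberg product, this condition on the $L$-function holds by theorems of Jacquet–Shalika and Shahidi. So the Selmer group should always be zero.

Such statements have mostly been proved with an Euler system and a reciprocity law. Grossi, Loeffler and Zerbes [GLZ] treat Asai representations in this way, at split ordinary primes with big image, following work on $\mathrm{GL}_2\times\mathrm{GL}_2$ [KLZ] and $\mathrm{GSp}_4\times\mathrm{GL}_2$ [LZ]. In arbitrary rank, the closest results concern the central point [LTXZZ, Pe] and the adjoint representation at $s=1$ [NT1, Th, AHTW].

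In this paper we treat non-central critical twists in arbitrary rank and at every prime. We use congruences between automorphic forms, which by Ribet's method normally give *lower* bounds for Selmer groups. We turn them into upper bounds in three steps.

1. Over a family with tame ramification at auxiliary primes, we construct a meromorphic period map whose poles are accounted for by Selmer classes.
2. We compute an Euler factor, which shows that the map has a pole.
3. We choose the auxiliary primes so that the Selmer locus lies in an irreducible hypersurface. This hypersurface is then polar. However, a non-zero class in $H^1_f(F,V)$ would produce a point on it at which the map is regular.

Several ideas are borrowed. Congruences with non-tempered lifts were used to construct Selmer classes in [BC1], and endoscopic congruences were used for Rankin–Selberg products in [BDS]. Urban [Ur] proposed extracting Euler systems from congruences in tame towers, and Wake [Wa] studies tame families of congruences. Patching by ultrafilters without residual hypotheses comes from [Pa, NT1, Th], and patched Galois cohomology from [Sw]. The first steps in our choice of primes follow [MRu].

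### 1.2. Main results

Let $F$ be totally real or CM, and let $p$ be any prime. We call a $p$-adic representation of $G_F$ *automorphic* if it is attached to a regular algebraic, polarizable, cuspidal representation of some $\mathrm{GL}_n(\mathbb A_F)$ [BLGGT, §2.1]. It is *strongly irreducible* if it is absolutely irreducible on every open subgroup.

A pure representation of weight $w$ is *critical* if, for each Hodge–Tate weight $h$, exactly one of $h$ and $w-h$ is negative. For CM fields this is Deligne's condition. For totally real fields it is Deligne's condition together with the absence of Hodge type $(w/2,w/2)$. The *central* twist is the one with $w=-1$.

**Theorem A.** *Let $\rho_1,\rho_2$ be strongly irreducible automorphic representations of $G_F$, of any dimensions. Suppose that*

- *$V=\rho_1\otimes\rho_2$ is critical, of weight $w\ne-1$;*
- *at each embedding of $F$, any two Hodge–Tate weights of $\rho_2$ differ by at least $|w+1|$.*

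*Then $H^1_f(F,V)=0$.*

There is no hypothesis on slopes, ramification or residual images. The product $V$ may be reducible and may have repeated Hodge–Tate weights, and we do not need it to be automorphic.

We say that $\rho_1$ *interlaces* $\rho_2$ if, at each embedding and for any weights $b<b'$ of $\rho_2$, there is a weight $a$ of $\rho_1$ with $a+b<w/2<a+b'$. For $\mathrm{GL}_n\times\mathrm{GL}_{n-1}$ this is the usual branching condition.

**Theorem B.** *For every $p$, the group $H^1_f$ vanishes for every non-central critical Tate twist of:*

1. *$\rho_1\otimes\rho_2$, where the $\rho_i$ are strongly irreducible and automorphic, and $\rho_1$ interlaces $\rho_2$;*
2. *$\mathrm{Sym}^aV_f\otimes\mathrm{Sym}^bV_g$, for non-CM newforms $f,g$ of the same weight $\ge2$, with $a+b$ odd;*
3. *$V_f\otimes V_g\otimes V_h$, for non-CM newforms of weights $2\le k_f<k_g\le k_h$;*
4. *the Asai representation of a non-CM quadratic Hilbert newform of weight $(k_1+2,k_2+2)$, where $k_1>k_2\ge0$ and $k_1\equiv k_2 \bmod 2$.*

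Part 4 is the Bloch–Kato statement of [GLZ, Theorem A] with all hypotheses on $p$ removed. We do not treat the central twist, or the pairs for which neither factor satisfies the second hypothesis of Theorem A.

Step 1 is Theorem 8.1.1, Step 2 is Lemma 8.2.1, and Step 3 is Theorem 9.3.1. The $L$-value enters only through Arthur's multiplicity formula.

## 2. Conventions

### 2.1. Galois representations

The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$, and Frobenius elements are geometric. Coefficients lie in a finite extension $E/\mathbb Q_p$ with integers $\mathcal O$, which we enlarge when necessary. For a representation $X$ we put
$$X[j]=X\oplus X(-1)\oplus\dots\oplus X(1-j),\qquad P_X(g;T)=\det(T-g\mid X),$$
with $X[j]=0$ for $j\le0$. We say that $X$ *divides* $Y$ if $P_X(g;T)$ divides $P_Y(g;T)$ for all $g$.

### 2.2. First reductions

The hypotheses of Theorem A are preserved by $V\mapsto V^*(1)$ and by solvable CM base change, and restriction is injective on $H^1_f$. Over an imaginary CM field, Poitou–Tate duality gives $\dim H^1_f(V)=\dim H^1_f(V^*(1))$ for critical $V$. So we may assume $w\ge0$. Put
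$$\rho=\rho_1,\quad \sigma=\rho_2^*,\quad n=\dim\rho,\quad m=\dim\sigma,\quad k=w+1,\quad M=n+mk.$$
Thus $V=\mathrm{Hom}(\sigma,\rho)$. The two hypotheses say exactly that $\rho\oplus\sigma[k]$ has distinct Hodge–Tate weights at each embedding.

After a further base change, and twisting $\rho$ and $\sigma$ by the same character, we may assume the following.

- $F/F^+$ is quadratic and unramified at all finite places, and $F^+\neq\mathbb Q$.
- $\rho^c\cong\rho^*(1-M)$ and $\sigma^c\cong\sigma^*(k-M)$.
- There is a finite set $S$ of places of $F^+$, all split in $F$ and including those above $p$, outside which all our data are unramified.

## 3. Setup: definite unitary groups

### 3.1. Parameters

Let $U_d/F^+$ be the unitary group of the form $\sum_{i\le d}x_i\bar x_i$. We only consider automorphic representations $\Pi$ with $U_d(\mathcal O_{F^+_v})$-fixed vectors at all inert places $v$.

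Such a $\Pi$ has a parameter $\boxplus\,\pi_i[k_i]$, with the $\pi_i$ cuspidal and conjugate self-dual [La, Cor. 5.3]. It therefore has a Galois representation $r(\Pi)=\bigoplus r_i[k_i]$, satisfying $r(\Pi)^c\cong r(\Pi)^*(1-d)$ and compatible with local Langlands at split places. The $r_i$ are de Rham and pure at every finite place [Ca]. Their polarizations are symmetric [BC2].

We use the following case of Arthur's multiplicity formula; see [Mok, CZ], and [AMR, MRe] for the real packets. The inputs left open in [Mok] are supplied by the preprints [AGIKMS, HD].

**Theorem 3.1.1.** *Let $\boxplus\,\pi_i[k_i]$ be a parameter which is unramified at inert places and has the infinitesimal character of an algebraic representation. The sum of the automorphic representations of $U_d$ with this parameter is irreducible or zero. It is non-zero if there is one summand. If there are two, it is non-zero exactly when a certain product of local signs equals $1$.*

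*These signs are $1$ at split places and at almost all inert places. At inert places they depend only on the ranks and the $k_i$. At real places they depend only on the $k_i$ and the archimedean components of the $\pi_i$.*

Here the root number in Arthur's character is factored using an additive character trivial on $\mathbb A_{F^+}$.

Choose a totally real quadratic extension of $F^+$, ramified only at places split in $F$, in which $S$ and the finitely many exceptional inert places split. Base change to it squares the product of signs. So we may assume that $\rho\oplus\sigma[k]=r(\Pi)$ for some $\Pi$ on $G=U_M$.

Let $H=U_{M-1}\subset G$. An automorphic representation of $G$ is *linked* to one of $H$ if the restrictions of its forms have a non-zero projection to the latter.

### 3.2. Two lemmas

**Lemma 3.2.1.** *Let $\Pi,\Pi'$ be irreducible representations of $\mathrm{GL}_d$ and $\mathrm{GL}_{d-1}$ over a non-archimedean field, with $\mathrm{Hom}_{\mathrm{GL}_{d-1}}(\Pi,\Pi')\ne0$. If one of them has the form $\Pi_0\times\prod_i(\chi_i\circ\det_j)$, then the cuspidal support of the other contains that of $\prod_i(\chi_i\circ\det_{j-1})$.*

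*Proof.* The restriction of $\Pi$ has a filtration with graded pieces $|\det|^{1/2}\Pi^{(i)}\times \mathrm{GG}_{i-1}$, where $\mathrm{GG}$ is the Gelfand–Graev representation [BZ]. So, for some $i$, there is a non-zero map from $|\det|^{1/2}\Pi^{(i)}$ to the left derivative ${}^{(i-1)}\Pi'$ [CS, §2]. Now apply the Leibniz rule. The only non-zero proper derivative of $\chi\circ\det_j$ is the first. It deletes the largest exponent, or the smallest in the case of the left derivative. ∎

This is a weak form of the relevance condition of [GGP]. For linked automorphic $\Pi,\Pi'$, and $\sigma'$ a cuspidal constituent of the parameter, it gives the following by Chebotarev:
$$\begin{aligned} r(\Pi)=\rho'\oplus\sigma'[k]\ &\Longrightarrow\ \sigma'[k-1]\text{ divides }r(\Pi'),\\ r(\Pi')=\omega'\oplus\sigma'[k-1]\ &\Longrightarrow\ \sigma'(-1)[k-2]\text{ divides }r(\Pi).\end{aligned}\tag{3.1}$$
A divisor need not be a summand, so we also need the next lemma.

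**Lemma 3.2.2.** *Let $r$ be semisimple of dimension $\le M$, over an algebraically closed field of characteristic $0$, and let $\Xi$ divide $r$. Suppose that $\Xi(\gamma)=1$ and that $r(\gamma)$ is semisimple with eigenvalues in $\{1,\zeta\}$, where $\zeta$ has order $>M$. Let $r_1$ be the sum of the constituents of $r$ on which $\gamma$ acts non-trivially. Then $r_1\oplus\Xi$ divides $r$.*

*Proof.* Let $\mu(t)$ act by $t$ on the $\zeta$-eigenspace, and trivially on the $1$-eigenspace and on $\Xi$. For a word $g_1\mu(t_1)\cdots g_a\mu(t_a)$, the remainder of $P_r$ modulo $P_\Xi$ has degree $\le M$ in each $t_i$. It vanishes when the $t_i$ are powers of $\zeta$, hence identically. So divisibility holds on the algebraic group $\mathcal G$ generated by $\mu$ and the image of $r\oplus\Xi$.

The conjugates of $\mu$ generate a connected reductive normal subgroup, which acts trivially on $\Xi$ and on $r/r_1$. Project a multiple of $\mu$ to its connected centre, and sum over the finite $\mathcal G$-orbit. We obtain a central cocharacter $\bar\mu$ of $\mathcal G$. Taking determinants shows that it acts on each constituent of $r_1$ by a positive power of $t$.

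Given $g$, choose $t$ so that $r_1(g\bar\mu(t))$ shares no eigenvalue with $\Xi(g)$. Then $P_\Xi(g)$ divides $P_{r/r_1}(g)$. ∎

### 3.3. An auxiliary representation

Put $n'=n+m-1$. Choose a split place $u\notin S$, of residue characteristic $>M$, which splits in all subextensions of $F(\mu_{p^\infty})/F$ of degree $\le M$.

**Proposition 3.3.1.** *The representation $\Pi$ is linked to some $\Pi'$ with $r(\Pi')=\omega\oplus\sigma[k-1]$. Here $\omega$ is automorphic, unramified outside $S\cup\{u\}$, and irreducible over $F(\mu_{p^\infty})$. Moreover, some element $\gamma_u$ of wild inertia at $u$ acts on $\omega$ as a scalar $\zeta\neq1$.*

*Proof.* Twist a depth-zero supercuspidal of $\mathrm{GL}_{n'}(F_u)$ by a wild character, so that some $\gamma_u$ acts on its parameter as a scalar $\zeta$ of order $>M$. The last piece of the filtration of $\Pi_u|_H$ is $\prod_{i\le m}(\chi_i\circ\det_{k-1})\times\mathrm{GG}_{n'}$, with the $\chi_i$ unramified. So $\Pi_u|_H$ meets the Bernstein block of this supercuspidal times unramified characters. Choose a non-zero $f\in\Pi$ in this block, spherical outside $S\cup\{u\}$.

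We have $G(\mathbb A)=SU_M(\mathbb A)H(\mathbb A)$. By strong approximation, some translate of $f$ at a place of $S$ has non-zero restriction to $H$. Let $\Pi'$ occur in this restriction.

Exactly one cuspidal summand $\pi'$ of its parameter is ramified at $u$. It has rank $\ge n'$ and string length $1$. By [PT, Theorem 1.7], its $\ell$-adic representation is irreducible for a positive density of primes $\ell$. Applying (3.1) and Lemma 3.2.2 at such an $\ell$ shows that its rank is $n'$. Applying them at $p$ gives the form of $r(\Pi')$.

If $\omega$ were reducible over $F(\mu_{p^\infty})$, it would have a non-trivial self-twist of order $\le n'$, trivial at $u$. This is impossible, since $\omega$ is irreducible at $u$. ∎

**Notation 3.3.2.** We add $u$ to $S$. The letter $J$ denotes one of $U_n,U_m,G,H$, and correspondingly
$$r_J=\rho,\quad \sigma,\quad \rho\oplus\sigma[k],\quad \omega\oplus\sigma[k-1].$$
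On $U_n$ and $U_m$ we renormalise all Galois representations by a fixed twist.

Fix sufficiently small levels at which the $r_J$ occur. We take them hyperspecial outside $S$, and also at $u$ for $U_n$ and $U_m$. For $G$ and $H$ we take them compatible with restriction, and deep enough that $f$ and its restriction occur. We also require that the local components of $\rho'\oplus\sigma'[k]$ and $\omega\oplus\sigma'[k-1]$ have fixed vectors at $S$ whenever those of $\rho'$ and $\sigma'$ do.

Let $X_J^0$ be the $r_J$-eigenspace. By Theorem 3.1.1, it is absolutely irreducible under the Hecke algebra $\mathcal H$ at $S$.

**Lemma 3.3.3.** *There is a $g\in G_F$ with $\varepsilon(g)=1$ such that $(\rho\oplus\sigma)(g)$ has distinct eigenvalues, none of which is an eigenvalue of $\omega(g)$.*

We call such a $g$ a *Taylor–Wiles element*.

*Proof.* Let $\mathcal G$ be the identity component of the Zariski closure of the image of $(\rho,\sigma,\omega,\varepsilon)$, and $\mathcal G_1$ that of $\ker\varepsilon$. Then $\mathcal G_1$ contains the derived group of $\mathcal G$. It suffices to show that the relevant weights are distinct on a maximal torus of $\mathcal G_1$.

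By Sen's theorem, $\mathcal G$ contains the Hodge–Tate cocharacters. So the weights of $\rho$ are distinct. They differ by sums of roots, by strong irreducibility, so they remain distinct on $\mathcal G_1$. The same holds for $\sigma$.

Suppose that a weight of $Y=\mathrm{Hom}(\sigma,\rho)$, $\mathrm{Hom}(\sigma,\omega)$ or $\mathrm{Hom}(\omega,\rho)$ becomes trivial. It then extends to a character of $\mathcal G$, equal to some $\varepsilon^{-a}$ on an open subgroup of $G_F$. Thus $Y$ has weight $2a$, and $a$ is one of its Hodge–Tate weights. But the three weights are $w$, $w-1$ and $1$, and the regularity of $r_G$ and $r_H$ excludes this. ∎

## 4. Auxiliary primes

### 4.1. Patched Galois groups

Fix a non-principal ultrafilter on the indices $\nu\in\mathbb N$. The terms "almost all" and "lim" refer to it. For subsets $Y_\nu$ of a profinite set, $\lim Y_\nu$ is the set of limits of sequences $y_\nu\in Y_\nu$.

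**Definition 4.1.1.** An *auxiliary prime* $v$ is a sequence of places $v_\nu$ of $F$ outside $S$, split over $F^+$, whose norms tend to $1$ in $\mathbb Z_p$. It carries a *label*, either $\rho$ or $\sigma$.

Let $\Sigma$ be a finite set of auxiliary primes, lying for each $\nu$ over distinct places of $F^+$. Let $F_1/F^+$ be a finite Galois extension containing $F$, unramified outside $S$, which trivialises the reductions of $\rho,\sigma,\omega,\varepsilon$. Let $\Gamma^+_\nu$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $F_1$ unramified outside $S$ and the places below the $v_\nu$.

By class field theory, these groups have boundedly many generators. So we may choose surjections $\mathfrak F^+\to\Gamma_\nu^+$ from one free profinite group of finite rank. We arrange that fixed elements $c,\mathrm{Fr}_v,\tau_v$ map to complex conjugation, to a Frobenius at $v_\nu$, and to the generator of inertia given by a fixed basis of $\mathbb Z_p(1)$. Put
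$$\Gamma^+=\mathfrak F^+/\lim\ker(\mathfrak F^+\to\Gamma^+_\nu),$$
and let $\Gamma$ and $\mathfrak F$ be the subgroups corresponding to $F$.

Each finite quotient of $\Gamma^+$ is a quotient of almost all $\Gamma_\nu^+$. The representations $\rho,\sigma,\omega,\varepsilon$ give representations of $\Gamma$, and the decomposition groups at $S$ map to $\Gamma$. The elements $\mathrm{Fr}_v$ and $\tau_v$ commute, and killing $\tau_v$ removes $v$ from $\Sigma$. By Chebotarev, every $g\in\Gamma$ with $\varepsilon(g)=1$ is the Frobenius of a new auxiliary prime.

A *Taylor–Wiles prime* is an auxiliary prime whose Frobenius is a Taylor–Wiles element, together with a choice of eigenvalue $\alpha_v$ on its label.

### 4.2. Duality

For $v\in S$, let $H^i(v,-)$ be local Galois cohomology. For $v\in\Sigma$, let it be the cohomology of $\mathbb Z^2=\langle \mathrm{Fr}_v,\tau_v\rangle$. A class is *unramified* at $v\in\Sigma$ if it vanishes on $\langle\tau_v\rangle$.

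**Proposition 4.2.1** (cf. [Sw, §2]). *Let $X$ be a finite-dimensional representation of $\Gamma^+$ over $E$.*

1. *There are perfect pairings between $H^1(v,X)$ and $H^1(v,X^*(1))$, whose sum over $S\cup\Sigma$ vanishes on global classes.*
2. *For $v\in\Sigma$, the unramified subspace has dimension $h^0(v,X)$, and its annihilator is the unramified subspace. If $\tau_v$ acts trivially and $y$ is unramified, then $\langle x,y\rangle_v=\langle x(\tau_v),y(\mathrm{Fr}_v)\rangle$, up to a universal sign.*
3. *For any local conditions $L_v$,*
$$\dim\mathrm{Sel}(X)-\dim\mathrm{Sel}^*(X^*(1))=h^0(X)-h^0(X^*(1))+\sum_{v\in S\cup\Sigma}\bigl(\dim L_v-h^0(v,X)\bigr)-\sum_{v\mid\infty}h^0(v,X).$$

*Proof.* Let $T$ be a stable lattice. For fixed $i$ and almost all $\nu$, the groups $H^0$ and $H^1$ of $T/p^i$ for $\Gamma^+$ and for $\mathbb Z^2$ agree with the corresponding Galois cohomology groups at level $\nu$. The pairings are also independent of $\nu$, for almost all $\nu$. Apply Tate duality, reciprocity and the Greenberg–Wiles formula to $T/p^i$, and let $i\to\infty$. ∎

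## 5. Tame families

### 5.1. Patched modules

Let $J$ have rank $d$. For $v\in\Sigma$, let $j$ be the number of twists of the label of $v$ in $r_J$. For the four groups, $j=1,0,1,0$ if the label is $\rho$, and $j=0,1,k,k-1$ if it is $\sigma$.

Identify $\mathrm{GL}_d(F_{v_\nu})/\mathrm{GL}_d(\mathcal O_{v_\nu})$ with lattices $\mathcal L=\mathcal O_{v_\nu}^dg^{-1}$ of row vectors. Our level structure is a $j$-dimensional subspace of $\varpi^{-1}\mathcal L/\mathcal L$, together with a basis of its determinant up to scalars of order prime to $p$.

Let $\mathcal M_{J,\nu}$ be the module of integral forms with these level structures, localised at the reduction of $r_J$. It is free over the group ring $\Lambda_\nu$ of diamond operators, which is a quotient of $\Lambda=\mathcal O[[s_v:v\in\Sigma]]$. We normalise $\xi_v=1+s_v$ to correspond to $\tau_v$.

If an eigenform has $\xi_v\ne1$, its local component is induced from a twist of a spherical representation of $\mathrm{GL}_j\times\mathrm{GL}_{d-j}$. So its Galois representation satisfies
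$$(\tau_v-1)(\tau_v-\xi_v)=0,\qquad \xi_v\text{ has multiplicity }j.\tag{5.1}$$
The Bernstein algebra $C_v=\mathcal O[X_1^{\pm1},\dots,X_d^{\pm1}]^{S_j\times S_{d-j}}$ acts on $\mathcal M_{J,\nu}$ [Th, §3]. On such an eigenform, $X_1,\dots,X_j$ are the eigenvalues of $\mathrm{Fr}_v$ on the $\xi_v$-eigenspace, and the other $X_i$ are the remaining eigenvalues.

Let $\mathbb T$ be the $E$-algebra generated by the $C_v$ and by finitely many fixed unramified Hecke operators which cut out $X_J^0$ at the original level.

Let $\mathcal M_J$ be the inverse limit, over open ideals $\mathfrak a\subset\Lambda$, of the ultraproducts of the $\mathcal M_{J,\nu}/\mathfrak a$. For a closed point $x$ of $\mathrm{Spec}\,\Lambda[1/p]$, with completed local ring $(A,\mathfrak m)$, put $\mathcal M_{J,A}=\varprojlim\mathcal M_J\otimes A/\mathfrak m^i$. These are completions of free modules, possibly of infinite rank.

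### 5.2. Isolated eigensystems

**Definition 5.2.1.** Let $y$ be a prime of $A$. A character $\vartheta:\mathbb T\to\kappa(y)$ is *isolated* if the localisation of $\mathcal M_{J,A}\otimes\kappa(y)$ at $\vartheta$ is isomorphic to $X_J^0\otimes\kappa(y)$ as an $\mathcal H$-module.

Since $\mathbb T$ is noetherian, a finite-length localisation at a maximal ideal is a direct summand. So the completion of $\mathcal M_{J,A}$ at $y$ splits as $X_J\oplus Y_J$, where $X_J$ is finite free and lifts this localisation. We write $e$ for the projector to $X_J$. By Nakayama's lemma, $\mathcal H$ generates $\mathrm{End}(X_J)$. Hence every operator commuting with $\mathcal H$ and $\mathbb T$ acts on $X_J$ by a scalar.

**Lemma 5.2.2.** *Let $\Sigma=\Sigma_0\sqcup\Sigma_1$, and suppose $s_v\in y$ for $v\in\Sigma_1$. Take an isolated eigensystem of level $\Sigma_0$ at $y$. Suppose that its Hecke polynomial at each $v\in\Sigma_1$ with $j>0$ is $(T-\alpha_v)^jR_v(T)$, with $R_v(\alpha_v)\neq0$. Then these factorisations define an isolated eigensystem of level $\Sigma$. The projector $e$ and the trace map give isomorphisms between the two eigenspaces.*

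*Proof.* We treat one $v$ at a time, following [Th]. Let $W$ be the fibre at $y$ of the patched module with Iwahori level at $v$. As the norms of the $v_\nu$ tend to $1$, the Iwahori–Hecke algebra acts through $E[X_i^{\pm1}]\rtimes S_d$. The two fibres to be compared are $W^{S_d}$ and $W^{S_j\times S_{d-j}}$.

Let $C$ be the ring of $S_d$-invariants, let $\mathfrak r=\prod_{a\le j<b}(X_a-X_b)$, and put $C'=C_v[1/p\mathfrak r]$. The map $C\to C'$ is étale. Moreover, $E[X_i^{\pm1}]\otimes_CC'$ is a product of rings indexed by the $j$-subsets $I\subset\{1,\dots,d\}$, which $S_d$ permutes. Hence
$$W^{S_d}\otimes_CC'\cong W^{S_j\times S_{d-j}}[1/\mathfrak r].$$
Localising gives the result. Explicitly, an old eigenvector decomposes as $f=\sum_If_I$, with $ef=f_{\{1,\dots,j\}}$, and the trace of $ef$ is $f$. ∎

### 5.3. Families of Galois representations

Let $R_J$ be the ring of pseudodeformations of the reduction of $r_J$, as a representation of $\mathfrak F$. It is noetherian [Ch, Prop. 3.7], and its universal Cayley–Hamilton algebra is finite over it [WE, Prop. 3.6].

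Let $R$ be a complete noetherian local $R_J\hat\otimes\Lambda$-algebra with finite residue field, and let $\mathcal E$ be the base change of that algebra to $R$. For each $\nu$, let $\mathcal Z_\nu$ be a finite set of points of $R$ which come from eigenforms in $\mathcal M_{J,\nu}$ with all $\xi_v\neq1$. Let $I_\nu\subset R$ be their ideal, and let $\mathcal I_\nu\subset\mathcal E$ be the common kernel of their Galois representations.

**Lemma 5.3.1.** *The algebra $\mathcal E_\infty=\mathcal E/\lim\mathcal I_\nu$ is Cayley–Hamilton over $R/\lim I_\nu$. The group $\mathfrak F$ acts on it through $\Gamma$, and any identity which holds on all the $\mathcal Z_\nu$ holds in it. Its continuous modules of finite dimension over $E$ are de Rham at $p$.*

*Proof.* Each finite quotient of $\mathcal E_\infty$ is a quotient of almost all $\mathcal E/\mathcal I_\nu$. This gives the first assertions. Since the level and weight are fixed at $p$, the $\mathcal E/\mathcal I_\nu$ are lattices in representations which have bounded weights and are semistable over a fixed extension. Liu's theorem [Li] says that a lattice whose finite quotients are subquotients of such lattices is itself semistable over that extension. ∎

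Put $R^0=R_{U_n}\hat\otimes R_{U_m}\hat\otimes\Lambda$. A *regular point* of level $\nu$ is a triple $(\rho',\sigma',\xi)$, where $\xi$ is a character of $\Lambda_\nu$ with every $\xi_v$ of order $>M$, and $\rho',\sigma'$ are irreducible representations attached to eigenforms of character $\xi$ on $U_n,U_m$. Let $B_\nu$ be the quotient of $R^0$ by the ideal of these points.

**Proposition 5.3.2.** *Isolated eigensystems at $x$ for $U_n$ and $U_m$ define a continuous map $R^0\to A$, which kills $\lim\ker(R^0\to B_\nu)$.*

*Proof.* Let $R'=R_{U_n}\hat\otimes\Lambda$. The ring $\prod_\nu R'$ acts on $X_{U_n}$ by a character. Modulo $\mathfrak m^i$ it preserves a lattice, so its image is finite over $\mathcal O$. A sequence tending to $0$ lies, for each $a$ and almost all $\nu$, in the finitely generated ideal $\mathfrak m_{R'}^a$. So it acts as $0$, and the character factors through $\lim:\prod_\nu R'\to R'$.

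We shall only use eigensystems whose pseudocharacters at $x$ are absolutely irreducible, and we assume this. Then some discriminant $\det(\mathrm{tr}\,g_ag_b)_{a,b\le n^2}$ is a unit in $A$. Its product with $\prod_v(\xi_v^{M!}-1)$ is non-zero in the domain $A$, and vanishes at every point which is not regular. So a sequence vanishing at the regular points maps to $0$.

The same holds for $U_m$. Finally, $B_\nu$ is the tensor product over $\mathcal O$ of the two corresponding rings, each taken with the variables of its own label. ∎

We call $x$ *admissible* if we are given such eigensystems, and each chosen $\alpha_v$ is a simple eigenvalue of $\mathrm{Fr}_v$ on its label. We then obtain representations $\rho_A,\sigma_A$, and from them representations $r_{J,A}$, with $\omega$ held constant.

The trace forms of $\rho_A$ and $\sigma_A$ are non-degenerate, so they are modules over the algebras of Lemma 5.3.1. They therefore have the following properties.

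- They factor through $\Gamma$, are polarized as in §2.2, and are unramified at $u$. Their Artinian quotients are de Rham.
- The element $\tau_v$ acts by $\xi_v$ on the $\alpha_v$-eigenline of its label. It acts trivially on the complement and on the other representation.
- Each depends only on the variables of its own label.

By Lemma 5.2.2, the origin is admissible for any set of Taylor–Wiles primes. Adding primes with a simple eigenvalue preserves admissibility, and setting the new variables to $0$ recovers the old family.

### 5.4. Analytic continuation

Let $\Sigma=P$ consist of Taylor–Wiles primes. A *small disc* is $\mathcal D=\mathrm{Spec}\,\mathcal O[[s_v/p^b]][1/p]$ for large $b$. We shrink it freely.

**Proposition 5.4.1.** *The decomposition $X_J\oplus Y_J$ at the origin extends over $\mathcal D$, as do the representations $\rho_A,\sigma_A$. The eigensystem on $X_J$ is isolated at every prime of every completed local ring of $\mathcal D$ at a closed point.*

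*Proof.* By the proof of Lemma 5.2.2, a fixed power of the product of the elements $\mathfrak r$ has finite rank on the fibre at the origin. So some $t\in\mathbb T$ acts on that fibre as $e$.

Over $\mathcal D$, the operator $t$ is $p$-adically close to this constant idempotent. Hence the completed module splits into a finite free part, where $t$ is close to $1$, and a part where $t$ is close to $0$. This proves the claims about $X_J$. The pseudocharacters then take values in $\mathcal O(\mathcal D)$. They come from representations after shrinking, since they are absolutely irreducible at the origin. ∎

## 6. Selmer modules

### 6.1. Definitions

We consider the following $\Gamma^+$-modules in families.

- The *cross modules* are the inductions from $\Gamma$ of $\mathrm{Hom}(\sigma(-i),\rho)$ for $0\le2i\le k-1$, and of $\mathrm{Hom}(\sigma(-i),\omega)$ for $0\le2i\le k-2$. We still write $V$ for the first of these.
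- The *adjoint modules* are the two extensions to $\Gamma^+$ of $\mathrm{ad}^0\sigma(-i)$, for $0\le i<k$.
- The modules $\mathrm{ad}\,\rho$, $\mathrm{ad}\,\sigma$ and $\mathrm{ad}\,\omega$ have $c$ acting by $X\mapsto-X^*$.

We impose $H^1_g$ at $p$, and no condition elsewhere in $S$. At $\Sigma$ we impose no condition for cross modules, and the unramified condition for the others.

For each such $W$, the functor $N\mapsto\mathrm{Sel}(W\otimes N)$ on finite-length $A$-modules is left exact. For the unramified condition, this is because local cohomology only sees the summand where $\mathrm{Fr}_v$ is residually unipotent, and $\tau_v$ is trivial there. So there is a finite $A$-module $\mathcal S(W)$ with
$$\mathrm{Sel}(W\otimes N)=\mathrm{Hom}_A(\mathcal S(W),N).$$
Setting $s_v=0$ recovers the module of level $\Sigma\setminus\{v\}$. For cross modules this holds after inverting $\det(\mathrm{Fr}_v-1\mid W)$.

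On a small disc, these modules are the completions of a coherent module. Indeed, cocycles are represented by a finite module, and coboundaries split off because $H^0=0$. The unramified condition is linear. The de Rham condition is closed by [Ki, Theorem 2.5.5], applied to the universal extension. That theorem says that the locus where a family is semistable with bounded weights is a closed subscheme, over which $D_{\mathrm{st}}$ is a vector bundle.

**Note 6.1.1.** All these $W$ are pure of weight $\ge0$ at the origin. So we have
$$H^0(v,W^*(1))=0\ \ (v\in S),\qquad D_{\mathrm{cris}}(W^*(1))^{\varphi=1}=0$$
there, and hence on $\mathcal D$. Thus the Selmer group at the origin is $H^1_f$. The dual conditions are $H^1_e$ at $p$, and zero elsewhere in $S$.

Thorne [Th] proves that $H^1_f(F^+,\mathrm{ad}\,r)=0$ for any automorphic $r$ which is irreducible over $F(\mu_{p^\infty})$. Hence $\mathcal S(\mathrm{ad}\,\rho)=\mathcal S(\mathrm{ad}\,\omega)=0$ on $\mathcal D$, and this persists on adding primes.

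For cross modules, adjoint modules and $\mathrm{ad}\,\sigma$, Proposition 4.2.1 gives, at closed points of $\mathcal D$,
$$\dim\mathrm{Sel}(W\otimes N)-\dim\mathrm{Sel}^*(W^*(1)\otimes N^*)=\chi(W)\dim N.\tag{6.1}$$
Here $\chi(W)$ is the number of negative Hodge–Tate weights minus $\sum_{v\mid\infty}h^0(v,W)$. It is $0$ for cross modules, since they are critical, and it is $0$ for $\mathrm{ad}\,\sigma$. It is $\le0$ for adjoint modules. Indeed, at each embedding these have at most $m(m-1)/2$ negative weights, while $h^0$ is $m(m-1)/2$ or $m(m+1)/2-1$.

**Lemma 6.1.2.** *If $H^1_f(F,V)\ne0$, the support of $\mathcal S(V)$ in $\mathcal D$ has a component of codimension $\le1$ through the origin.*

*Proof.* Work at the origin, where $\mathcal S=\mathcal S(V)$ has $r_0=\dim H^1_f(F,V)$ generators. Choose an exact sequence $0\to E\to N_2\to N_3\to0$ of finite-length modules such that $\mathrm{Hom}(\mathcal S,N_3)\to\mathrm{Ext}^1(\mathcal S,E)$ is onto. One can take for $N_3$ a sum of copies of $\mathcal S/\mathfrak m^i$.

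The dual Selmer group for $N_3^*$ injects into that for $N_2^*$. So (6.1) gives
$$\dim\mathrm{Ext}^1(\mathcal S,E)=\dim\mathrm{Sel}(V\otimes N_3)-\dim\mathrm{Sel}(V\otimes N_2)+r_0\le r_0.$$
Thus $\mathcal S$ has a square presentation. ∎

### 6.2. Monodromy

**Lemma 6.2.1.** *At any point of $\mathcal D$ where $s_v\ne0$, the conjugates of $\tau_v$ generate a Zariski-dense subgroup of the general linear group of its label.*

*Proof.* After shrinking $\mathcal D$, the label is everywhere absolutely irreducible on the intersection of the open subgroups of $\Gamma$ of index $\le M$. Also, $\xi_v$ has infinite order. So the Zariski closure of the image is primitive, and contains the torus $\mathrm{diag}(t,1,\dots,1)$.

By Clifford's theorem, its Lie algebra acts isotypically. As it contains the matrix unit $E_{11}$, it acts irreducibly. Grading by $\mathrm{ad}\,E_{11}$ then shows that it contains all $E_{1i}$ and $E_{i1}$. So it is the full matrix algebra, in which $E_{11}$ generates the whole algebra as an ideal. ∎

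### 6.3. Generic vanishing

**Proposition 6.3.1.** *By adding Taylor–Wiles primes to $P$, we can make $\mathcal S(W)$ torsion for every cross module and every adjoint module $W$.*

*Proof.* Let $A$ be the completed local ring at the origin, let $K=\mathrm{Frac}\,A$, and put $\mathfrak g=\mathrm{ad}\,\sigma_A$. We may assume that $P$ contains a prime labelled $\sigma$. By Lemma 6.2.1, $W_K$ is absolutely irreducible. By determinants, it is not isomorphic to $W_K^*(1)$ or to a constituent of $\mathfrak g_K^*(1)$.

Adding a prime cannot increase the rank of any $\mathcal S(W)$. So it suffices to lower one positive rank. Choose a non-zero map $\mathcal S(W)\to A$, represented by a cocycle $b$. The Lie algebra $\mathfrak g$ acts on $W$. Let $\mathcal X=\mathfrak g\oplus W$, with the action
$$g(X,w)=\bigl(gX,\ gw-(gX)\,b(g)\bigr).$$
We give $\mathcal X$ the same conditions as before at $S$, and the unramified condition at $P$.

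*A dual class.* Formula (6.1) holds for $\mathcal X$, with $\chi(\mathcal X)\le0$. Also, $\mathrm{Sel}(W\otimes N)$ injects into $\mathrm{Sel}(\mathcal X\otimes N)$. So $\dim\mathrm{Sel}^*(\mathcal X^*(1)/\mathfrak m^i)$ grows at least like $\dim A/\mathfrak m^i$. The dual Selmer functor is left exact by Note 6.1.1, so it is represented by a finite module. By the growth estimate, this module has positive rank. We obtain a non-torsion class $y\in H^1(\Gamma^+,\mathcal X^*(1))$ satisfying the dual conditions.

*A prime.* Let $g\in\Gamma$ be a Taylor–Wiles element, and let $e_\alpha\in\mathfrak g$ be an eigenprojector of $\sigma_A(g)$. There is a unique $g$-fixed vector $\tilde e_\alpha\in e_\alpha+(g-1)W$. We claim that $\langle\tilde e_\alpha,y(g)\rangle\ne0$ for some choice of $g$ and $\alpha$.

Let $\mathcal G$ be the Zariski closure over $K$ of the image of $\Gamma^+$ under $b$, $y$ and the inductions of $\rho_A,\sigma_A,\rho,\sigma,\omega,\varepsilon$. Reductive groups have no $H^1$. So its unipotent radical has non-zero image under each non-trivial class.

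If the image of $y$ in $H^1(W_K^*(1))$ is non-zero, the radical therefore surjects onto $W_K\oplus W_K^*(1)$. Its commutators then form a non-zero submodule $\mathfrak a\subset\mathfrak g_K^*(1)$, since $\mathfrak g$ acts non-trivially on $W$. Otherwise we may take $y$ to have values in $\mathfrak g_K^*(1)$, and the radical again contains such an $\mathfrak a$.

Since $\mathfrak a$ has no $\Gamma$-coinvariants, it lies in the closure of $\Gamma\cap\ker\varepsilon$. Since it is stable under $\mathrm{GL}_m$, it pairs non-trivially with every rank-one projector. Translating $g$ by $\mathfrak a$ therefore changes the pairing, and preserves the Taylor–Wiles condition. Both requirements on $g$ are Zariski-open, so the claim follows.

*Conclusion.* Add a prime $v$ labelled $\sigma$, with this Frobenius and eigenvalue. Suppose that the rank does not drop. Then the new Selmer module is free at the prime $(s_v)$. So $ab$ lifts to the new family, for some non-zero $a\in A$.

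Differentiate the pair $(\sigma,ab)$ with respect to $s_v$ at $s_v=0$. Multiplying the $\mathfrak g$-component of the result by $a$ gives a cocycle $x$ with values in $\mathcal X$. It is de Rham at $p$. It is unramified at the old primes, because the conjugacy class of the image of their inertia does not vary. At $v$, the vector $x(\tau_v)$ is fixed by $g$. Its $\mathfrak g$-component is $ae_\alpha$, and its $W$-component lies in $(g-1)W$ by the local condition. So $x(\tau_v)=a\tilde e_\alpha$.

The local pairings of $x$ and $y$ therefore vanish everywhere except at $v$, where the pairing is non-zero. This contradicts Proposition 4.2.1. ∎

## 7. Congruences

### 7.1. Annihilators of the lifting ideal

Let $x\in\mathcal D$ be admissible for a set $\Sigma\supset P$ which contains a prime labelled $\rho$. Let $J=G$ or $H$, and put $R=R_J\hat\otimes R^0$. The formula for $r_J$ defines a retraction $\vartheta:R\to R^0$. Let $\mathcal J$ be its kernel. We also write $\vartheta$ for the composite $R\to A$.

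Let $\mathcal Z_\nu$ be the set of points $(\Pi,\rho',\sigma',\xi)$, where $(\rho',\sigma',\xi)$ is regular and $\Pi$ occurs in $\mathcal M_{J,\nu}$ with character $\xi$. For $J=G$, let $\mathcal Z_\nu^\flat$ be the subset where $\sigma'(-1)[k-2]$ divides $r(\Pi)$.

By Theorem 3.1.1, every regular point has a *lift* in these sets, meaning a point at which $\mathcal J$ vanishes. Its eigenspace has dimension between $1$ and a constant $C_0$ independent of $\nu$.

**Proposition 7.1.1.** *Let $z$ be a prime of $A$ containing none of the $s_v$, and lying outside the supports of the $\mathcal S(W)$ for adjoint $W$.*

1. *Suppose that $z$ also lies outside the supports for all cross modules. Then there are $h_\nu\in R$ such that $h_\nu\mathcal J$ vanishes on $\mathcal Z_\nu$ and $\vartheta(\lim h_\nu)\notin z$.*
2. *Suppose that $J=G$ and that $z$ lies outside the support of $\mathcal S(V)$. Then the same holds with $\mathcal Z^\flat_\nu$ in place of $\mathcal Z_\nu$.*

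*Proof.* Apply Lemma 5.3.1 to the relevant sets. Because lifts exist, we have $R/\lim I_\nu=B_\infty\oplus\bar{\mathcal J}$. Here $B_\infty=R^0/\lim\ker(R^0\to B_\nu)$, and $\bar{\mathcal J}$ is the image of $\mathcal J$. Put $\mathcal N=\bar{\mathcal J}/\bar{\mathcal J}^2\otimes_{B_\infty}A$. We first show that $\mathcal N_z=0$.

*Step 1: extensions.* Base change $\mathcal E_\infty$ to $A\oplus\mathcal N$. The constituents $r_a$ of $r_{J,A}$ are absolutely irreducible and distinct modulo $\mathfrak m$. By [BC1, §§1.4–1.5], we obtain a generalised matrix algebra, with blocks $\mathcal A_{ab}$ satisfying $\mathcal A_{ab}\mathcal A_{ba}\subset\mathcal N$ for $a\neq b$. Put
$$\mathcal B_{ab}=\mathcal A_{ab}\Big/\Bigl(\mathcal N\mathcal A_{ab}+\sum_{a'\neq a,b}\mathcal A_{aa'}\mathcal A_{a'b}\Bigr).$$
The $(a,b)$-block defines a class in $H^1(\Gamma,\mathrm{Hom}(r_b,r_a)\otimes\mathcal B_{ab})$, which remains non-zero in every non-zero quotient of $\mathcal B_{ab}$.

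The corresponding extension is a module over the algebra, so it is de Rham. If $r_a$ and $r_b$ are both twists of $\sigma$, then (5.1) shows that $\prod_vs_v$ times the class is unramified at $\Sigma$.

Suppose that $\mathrm{Hom}(r_b,r_a)$ has weight $\ge0$. It is then a cross module, the conjugate of one, or $\mathrm{ad}^0\sigma(-i)\oplus E(-i)$ with $i>0$. Soulé's theorem [So] gives $H^1_f(F,\mathbb Q_p(-i))=0$. So $\mathcal B_{ab}$ vanishes at $z$ whenever the corresponding Selmer module does.

*Step 2: closed paths.* In $\mathcal N\otimes\kappa(z)$, the products $\mathcal A_{ab}\mathcal A_{ba}$ are spanned by products along closed paths whose edges all have $\mathcal B\otimes\kappa(z)\neq0$. Every closed path has an edge of weight $\ge0$. So in case 1 these products vanish.

In case 2, call the constituents of $\sigma(-1)[k-2]$ the *middle* ones. Let $D_g\in R[T]$ be the quotient of the universal characteristic polynomial of $g$ by that of $\sigma(-1)[k-2]$. Take $v$ labelled $\rho$. Applying Lemma 3.2.2 to $\tau_v$ at each point of $\mathcal Z^\flat_\nu$ gives
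$$D_g(g)\,\mathcal E_\infty\,(\tau_v-1)=0.$$
Over $\kappa(z)$, the element $(\tau_v-1)/s_v$ is a primitive idempotent belonging to $\rho$. Choose $g$ for which $r_{G,A}(g)$ has distinct eigenvalues modulo $\mathfrak m$, as we may by regularity. Then $D_g(g)$ is invertible on the middle constituents. So $\mathcal A_{a\rho}\otimes\kappa(z)=0$ for middle $a$.

Thus a path through both $\rho$ and a middle constituent contributes zero. Every other closed path has an edge belonging to $V$, to $V^c$, or to some $\mathrm{ad}\,\sigma(-i)$ with $i>0$. So the products vanish in case 2 as well.

*Step 3: diagonal blocks.* Modulo these products, the diagonal blocks are first-order deformations of the $r_a$. They are de Rham, and their classes are unramified at $\Sigma$ after multiplying by $\prod_vs_v$. Those of $\rho$ and $\omega$ are polarized, since the total trace is.

These classes vanish at $z$. For $\rho$ and $\omega$ this is Note 6.1.1. For twists of $\sigma$ it follows from the hypothesis on adjoint modules, together with $H^1_f(F,\mathbb Q_p)=0$. So the trace has no component in $\mathcal N_z$. As these components generate $\mathcal N$, we conclude that $\mathcal N_z=0$.

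*Step 4: return to finite level.* By Nakayama's lemma, there is an $h\in R$ with $h\mathcal J\subset\lim I_\nu$ and $\vartheta(h)\notin z$. For generators $j_1,\dots,j_a$ of $\mathcal J$, write $hj_i\equiv\delta_{i,\nu}\bmod I_\nu$, with $\delta_{i,\nu}\to0$.

Because lifts exist, $\vartheta(I_\nu)\subset I_\nu$. So we may subtract $\vartheta(\delta_{i,\nu})$, and assume that $\delta_{i,\nu}\in\mathcal J$. By Artin–Rees, $\delta_{i,\nu}=\sum_l\epsilon_{il,\nu}j_l$ with $\epsilon_{il,\nu}\to0$. Now take $h_\nu=\det(h-\epsilon_\nu)$. ∎

### 7.2. Meromorphic projectors

By Proposition 5.3.2, a sequence of $B_\nu$-linear maps between the modules $\mathcal M_{J,\nu}\otimes_{\Lambda_\nu}B_\nu$ induces an $A$-linear map between the $\mathcal M_{J,A}$.

Assume that $\mathcal S(W)$ is torsion for all cross and adjoint $W$. Let $h_J$ be the operator given by Proposition 7.1.1(1) with $z=0$, and put
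$$e_J=h_J/\vartheta(h_J).$$
Let $\vartheta_J:\mathbb T\to A$ be the eigensystem defined by $r_{J,A}$ and the $\alpha_v$.

**Corollary 7.2.1.** *Suppose that $\vartheta_J$ is isolated at a prime $y$. Then $e_J$ is regular at $y$, and equals the projector to $X_J$ there. All sequences of Hecke operators act on $X_J$ through $r_{J,A}$.*

*Proof.* We have $h_J(t-\vartheta_J(t))=0$ for each sequence $t$ of unramified Hecke operators. The same holds for $t\in C_v$. Indeed, $s_v\alpha_v$ is the trace of $(\tau_v-1)\mathrm{Fr}_v$ on the label, so the identity holds after multiplying by a power of $s_v$, and $\mathcal M_{J,A}$ is torsion-free. Hence $h_J$ kills $Y_J$.

At each regular point, $h_\nu$ is $\vartheta(h_\nu)$ times a projector of rank between $1$ and $C_0$. So
$$\prod_{i=1}^{C_0}\bigl(\mathrm{tr}\,h_\nu-i\,\vartheta(h_\nu)\bigr)=0\quad\text{in }B_\nu.$$
If $h_J$ were zero, then in each finite quotient of the image of $R^0$ in $A/\mathfrak m^i$, all matrix entries of $h_\nu$ would vanish for almost all $\nu$. The traces would then tend to $0$, forcing $\vartheta(h_J)=0$.

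So $h_J$ acts on $X_J$ by a non-zero scalar. This scalar is $\vartheta(h_J)$, because $h_J^2=\vartheta(h_J)h_J$. ∎

In particular, if $P$ is as in Proposition 6.3.1, then $X_G$ and $X_H$ have the eigensystems $\vartheta_G$ and $\vartheta_H$ over all of $\mathcal D$.

## 8. The period map

### 8.1. Definition and poles

At an auxiliary place, $H$ fixes a vector $\mathbf e$ and preserves a complementary hyperplane $\mathbf V'$. We define
$$\mathrm{res}:\mathcal M_{G,\nu}\to\mathcal M_{H,\nu}$$
as follows. Evaluate at the lattices $\mathcal L'\oplus\mathcal O_{v_\nu}\mathbf e$, and sum over the subspaces which are not contained in $\mathbf V'$ and which meet it in the given subspace. Then project to the weight and residual eigensystem of $\Pi'$. The vector $\mathbf e$ identifies the determinants of the two subspaces, so this map is $\Lambda_\nu$-linear.

Assume that $\vartheta_H$ is isolated at $x$. The *period map* is
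$$\Phi=e_H\circ\mathrm{res}\circ e_G:\ \mathcal M_{G,A}\longrightarrow X_H\otimes\mathrm{Frac}\,A.$$
It is *regular* at a prime $z$ if its image lies in $X_H\otimes A_z$.

**Theorem 8.1.1.** *The map $\Phi$ is regular at each prime where $\vartheta_G$ is isolated. It is also regular at each prime $z$ satisfying the hypotheses of Proposition 7.1.1(2).*

*Proof.* The first claim follows from Corollary 7.2.1. For the second, let $h$ be the operator given by Proposition 7.1.1(2). By (3.1), the map $h_H\circ\mathrm{res}$ kills all eigenforms outside $\mathcal Z^\flat_\nu$ at finite level. So $h_H\circ\mathrm{res}\circ h$ kills $\mathcal J$, and in particular kills $h_G-\vartheta(h_G)$. Since $hh_G=\vartheta(h)h_G$, we get
$$\vartheta(h)\,\Phi=e_H\circ\mathrm{res}\circ h.\qquad∎$$

### 8.2. Euler factors

The next identity is a lattice-counting form of the unramified integral of Murase and Sugano [MS].

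**Lemma 8.2.1.** *In the setting of Lemma 5.2.2 for $G$, let $f$ be an old eigenvector, with Hecke polynomials $P_{G,v}$ for $v\in\Sigma_1$. Let $\ell$ be a linear map on the fibre for $H$ at level $\Sigma_0$, which is an eigenvector for the spherical operators at $\Sigma_1$, with Hecke polynomials $P_{H,v}$. Then*
$$\ell\bigl(\mathrm{tr}\,\mathrm{res}(ef)\bigr)=\prod_{v\in\Sigma_1}\operatorname*{Res}_{T=\alpha_v}\frac{P_{H,v}(T)}{P_{G,v}(T)}\cdot\ell(\mathrm{res}\,f).$$

*Proof.* We may treat one $v$. Powers of its norm tend to $1$, so we omit them.

Consider functions of a lattice $\mathcal L$ and a line $l\subset\varpi^{-1}\mathcal L/\mathcal L$. Let $\mathrm{res}_1$ be the sum over $l\not\subset\mathbf V'$. For $i\ge1$, the value of $X_1^if$ at $(\mathcal L,l)$ is the sum of $f$ over the lattices containing $\mathcal L$ with cyclic quotient of length $i$ and first step $l$.

A lattice containing $\mathcal L'\oplus\mathcal O_{v_\nu}\mathbf e$ meets $\mathbf V'$ in some $\mathcal L''\supset\mathcal L'$. It is then a cyclic extension of $\mathcal L''\oplus\mathcal O_{v_\nu}\mathbf e$, whose first step, if there is one, is not in $\mathbf V'$. By Tamagawa's identity, the generating series of all superlattices is the inverse of the reversed Hecke polynomial. Applying this to both groups gives
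$$\sum_{i\ge0}T^{-i-1}\,\ell(\mathrm{res}_1X_1^if)=\frac{P_{H,v}(T)}{P_{G,v}(T)}\,\ell(\mathrm{res}\,f).$$
The residue of the left side at $\alpha_v$ is $\ell(\mathrm{res}_1\sum_{I\ni1}f_I)$.

Finally, $\sum_{I\ni1}f_I$ is obtained by summing $ef$ over the subspaces containing $l$. Each subspace not contained in $\mathbf V'$ contains a number of such lines $l$ which is a power of the norm. So $\mathrm{res}_1\sum_{I\ni1}f_I=\mathrm{tr}\,\mathrm{res}(ef)$. ∎

For our eigensystems, $\varepsilon(\mathrm{Fr}_v)=1$. So the quotient of Hecke polynomials is $P_\omega/(P_\rho P_\sigma)$, evaluated at $\mathrm{Fr}_v$.

**Proposition 8.2.2.** *Let $P$ be as in Proposition 6.3.1. Then $e_H\circ\mathrm{res}:X_G\to X_H$ is non-zero at every point of a small disc.*

*Proof.* It suffices to treat the origin. By Proposition 3.3.1, some $f\in X^0_G$ has $\ell(\mathrm{res}\,f)\ne0$, where $\ell$ is the projection to $X_H^0$. The residues in Lemma 8.2.1 are non-zero at Taylor–Wiles primes. So $\ell\circ\mathrm{tr}$ does not kill $f'=\mathrm{res}(ef)$.

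At finite level, apply Lemma 3.2.1 at a prime $v$ labelled $\sigma$. It shows that, on any form linked to a lift, $X_1,\dots,X_{k-1}$ are the Frobenius eigenvalues on the ramified part of $\sigma'[k-1]$. As in Corollary 7.2.1, their symmetric functions therefore act through $\vartheta_H$ on the image of $\mathrm{res}\circ h_G$. Hence they do so on $\mathrm{res}(X_G)$, and on $f'$.

These operators generate $\mathbb T$, together with operators for which $\ell\circ\mathrm{tr}$ is equivariant. So $\mathbb Tf'$ has $\vartheta_H$ as a quotient, and $e_Hf'\ne0$. ∎

## 9. An equation for the Selmer locus

### 9.1. Choice of a base point

From now on, suppose that $r_0=\dim H^1_f(F,V)>0$. Put $\delta=2m$ and $a=2r_0+\delta^2+\delta+2$.

Choose $P$ as in Proposition 6.3.1. We require it to contain primes $w_i,w_i'$ for $0\le i\le a$, all labelled $\rho$, and at least two further primes of each label.

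Let $Z\subset\mathcal D$ be the component given by Lemma 6.1.2. It meets the subdisc $\{s_{w_i}=s_{w_i'}=0\text{ for all }i\}$ in codimension $\le1$. So at most one other coordinate vanishes on a component of the intersection. We can therefore choose a closed point $x$ in the intersection at which some variable of each label is non-zero.

Let $(A_P,\mathfrak m)$ be the completed local ring at $x$. Let $y\subset A_P$ be a minimal prime of $Z$, so that $y$ is principal. By semicontinuity, $1\le\dim\mathrm{Sel}(V_x)\le r_0$.

### 9.2. Kolyvagin primes

**Lemma 9.2.1.** *There are $g_i\in\Gamma$ which act trivially on $\sigma_{A_P}$ and $\varepsilon$, and by $\zeta$ on $\omega$, with the following property. The matrix $\rho_{A_P}(g_i)$ has a residually simple eigenvalue*
$$\alpha\equiv1+\lambda_is_{w_i}+\lambda_i's_{w'_i}\pmod{\mathfrak m^2},\qquad\lambda_i\lambda_i'\ne0.$$

*Proof.* Take a prime labelled $\rho$ whose variable is non-zero at $x$. A product $g$ of $n-1$ conjugates of its inertia generator has eigenvalue $1$ on the whole family. By Lemma 6.2.1, we can make this eigenvalue simple at $x$.

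Multiplying by a conjugate of $\tau_{w_i}$ changes the eigenvalue, to first order, by $s_{w_i}$ times the trace of a product of two rank-one projectors. This trace is non-zero for a suitable conjugate. Do the same for $w_i'$, and then multiply by $\gamma_u$. ∎

If $y\ne0$, at most one of these linear forms has a power proportional to the leading form of a generator of $y$. We discard that index, leaving at least $a$ indices.

A *Kolyvagin prime of type $i$* is a prime labelled $\rho$, with Frobenius $g_i\gamma$ and the eigenvalue above. Here $\gamma$ lies in the kernel $\mathbf N$ of $\rho_{A_P}/\mathfrak m^2$, $\sigma_{A_P}/\mathfrak m^2$, $\omega$ and $\varepsilon$. We consider sets $Q$ of such primes, of distinct types. The point $x$ is admissible for $P\cup Q$.

For $v\in Q$, let $U_v$ be the space of $\mathrm{Fr}_v$-invariants in $V_x\oplus V_x^c$. It has dimension $\delta$, and its complement is acyclic. So evaluation at $\mathrm{Fr}_v$ and $\tau_v$ identifies the local $H^1$ with $U_v^2$.

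Let $H_Q=\mathrm{Sel}(V_x)$ at level $P\cup Q$. Let $H_Q^*$ be the dual Selmer group with the conditions at $Q$ relaxed.

**Lemma 9.2.2.** *As $v$ ranges over the Kolyvagin primes of a new type, evaluation at $\mathrm{Fr}_v$ ranges over a Zariski-dense subset of $\mathrm{Hom}(H_Q,U_v)\times\mathrm{Hom}(H^*_Q,U_v^*)$.*

*Proof.* By Lemma 6.2.1, the $\Gamma$-modules $V_x$, $V_x^c$, $V_x^*(1)$ and $V_x^{c*}(1)$ are absolutely irreducible. They are pairwise non-isomorphic. Indeed, the determinant on inertia separates the first and fourth from the other two, and each of these two pairs differs by a twist by $\varepsilon^{w+1}$.

Take the ramified prime labelled $\rho$. The normal closure of its inertia has, under $\rho_x$, a $p$-adic Lie algebra which acts absolutely irreducibly and has non-zero trace. So it contains a non-trivial scalar. Hence the subgroup of $\Gamma/\mathbf N$ which is scalar on $\rho_x$ and trivial on $\sigma_x,\omega,\varepsilon$ acts on each of the four modules by a non-trivial character. This subgroup is abelian and normal, so their $\Gamma/\mathbf N$-cohomology vanishes.

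Restriction of classes to $\mathbf N$ is therefore injective. By Schur's lemma, evaluation at elements of $\mathbf N$ spans the displayed space. A coset of a spanning subgroup is Zariski-dense. ∎

### 9.3. Irreducibility

Let $A$ be the completed local ring at $x$ in level $P\cup Q$. For $v\in Q$, let $t_v$ be the linear part of $\alpha_v-1$. The linear forms $s_v,t_v$ are independent.

**Theorem 9.3.1.** *For a suitable non-empty $Q$, the module $\mathcal S(V)$ is annihilated by a prime element $\Theta\in A$.*

*Proof.* Put $\mathbf U=\bigoplus_{v\in Q}U_v^2$, and define
$$\tilde L:\mathbf U\to\bigoplus_vU_v,\qquad(a_v,b_v)_v\mapsto(s_va_v-t_vb_v)_v.$$
Let $L$ be its composite with $H_Q\to\mathbf U$. We shall make $L$ square, with $\det L$ an irreducible polynomial in the $s_v,t_v$.

*Step 1: a square matrix.* By Lemma 9.2.2, at most $r_0$ primes suffice to make localisation at $Q$ injective on both $H_Q$ and $H_Q^*$. By Proposition 4.2.1, these spaces then have dimension $\delta|Q|$ and are exact annihilators of each other. This remains true as $Q$ grows. Put $f_Q=\det L$.

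Choose a complement $\mathbf K$ to $H_Q$ in $\mathbf U$. On adding a prime $v$, evaluation at $\tau_v$ identifies $H_{Q\cup v}/H_Q$ with $U_v$. Lift $U_v$ to the classes whose localisations at $Q$ lie in $\mathbf K$. The new matrix is
$$\begin{pmatrix}L&\tilde LC\\ s_vB&s_vD-t_v\end{pmatrix},\qquad B:H_Q\to U_v,\quad C:U_v\to\mathbf K,\quad D\in\mathrm{End}(U_v).$$
Here $B$ is evaluation at $\mathrm{Fr}_v$. By reciprocity, $C$ is, up to sign, the transpose of evaluation on $H_Q^*$. So we can choose $(B,C)$ in any non-empty Zariski-open set. We have no control over $D$.

*Step 2: a non-zero determinant.* The generic corank of $L$ is at most $r_0$, as one sees by setting all $s_v=0$. At $t_v=1$, the Schur complement of the new matrix is $L+s_v\tilde LCB+O(s_v^2)$. If $L$ is singular, then for general $(B,C)$ the second term induces a non-zero map $\ker L\to\mathrm{coker}\,L$. So the corank drops.

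After at most $r_0$ further primes we have $f_Q\ne0$, and this persists as $Q$ grows. Add primes until $|Q|\ge\delta^2+2$.

*Step 3: an irreducible factor.* Let $Y\subset(\mathbb P^1)^Q$ be the locus $f_Q\ne0$. For $z\in Y$, put $R(z)=L^{-1}\tilde L|_{\mathbf K}$. Then
$$f_{Q\cup v}=f_Q\cdot\det\bigl(s_v(D-BR(z)C)-t_v\bigr).\tag{9.1}$$
We claim that, for general $(B,C)$, the map $z\mapsto BR(z)C$ dominates $\mathrm{End}(U_v)$, with geometrically irreducible generic fibre.

Let $\mathcal P$ be the space of pairs $(B,C)$, and consider the map $Y\times\mathcal P\to\mathrm{End}(U_v)\times\mathcal P$. Its self fibre product is cut out in $Y^2\times\mathcal P$ by the $\delta^2$ equations
$$B\,(R(z)-R(z'))\,C=0.$$
The graph of $-R(z)$ is $\ker\tilde L(z)$. So $R(z)-R(z')$ has rank $\delta$ times the number of coordinates in which $z$ and $z'$ differ.

If this rank $\varrho$ is at least $2\delta$, the solutions $(B,C)$ form an irreducible variety of codimension $\delta^2$. Indeed, the stratum where $(R(z)-R(z'))C$ has rank $\delta-i$ has codimension $\delta^2+i(\varrho-2\delta+i)$. The remaining pairs $(z,z')$ have codimension $|Q|-1>\delta^2$, so they support no component.

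The fibre product is therefore irreducible of codimension $\delta^2$. Its dimension gives dominance, and its irreducibility gives the rest of the claim.

By the claim, the function field of $\mathrm{End}(U_v)$ is algebraically closed in that of $Y$. The characteristic polynomial of a generic matrix is irreducible. Hence the second factor in (9.1) is irreducible over the function field of $Y$, *for every $D$*. By Gauss's lemma,
$$f_{Q\cup v}=g\,f',$$
where $f'$ is irreducible and involves $(s_v,t_v)$, and $g$ divides $f_Q$.

*Step 4: removing the old factors.* The matrix $R$ has a pole along each component of $f_Q=0$, because $\ker\tilde L$ meets $H_Q$ there. For general $(B,C)$, so does $\mathrm{tr}(BRC)$. The coefficient of $s_vt_v^{\delta-1}$ in (9.1) is $\pm f_Q\,\mathrm{tr}(D-BRC)$. Hence every irreducible factor of $f_Q$ has smaller multiplicity in $g$ than in $f_Q$.

The initial multiplicities are at most $\delta$, and each new factor disappears at the next step. So after $\delta$ further primes, $f_Q$ is irreducible. We have used at most $a$ primes in all.

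*Step 5: the element $\Theta$.* The module $\mathcal S(V)$ has $\delta|Q|$ generators. Since $\mathrm{Fr}_v$ and $\tau_v$ commute, its universal cocycle $b$ satisfies
$$(\tau_v-1)\,b(\mathrm{Fr}_v)=(\mathrm{Fr}_v-1)\,b(\tau_v).$$
Projecting to the summands lifting the $U_v$ gives $\delta|Q|$ relations. Their linear part is $L$, up to the signs of the rows coming from $V^c$. Their determinant $\Theta$ annihilates $\mathcal S(V)$. Its leading form is $\pm f_Q$, so it is prime. ∎

## 10. Proof of the main theorem and applications

### 10.1. Proof of Theorem A

Suppose that $H^1_f(F,V)\ne0$, and take $P,x,y,Q,\Theta$ as in §9. Let $\mathfrak s\subset A$ be the ideal generated by the $s_v$ for $v\in Q$, so that $A/\mathfrak s=A_P$. We regard $y$ as a prime of $A$ containing $\mathfrak s$. It lies in the support of $\mathcal S(V)$, so $\Theta\in y$.

For $v\in Q$, put
$$d_v=P_\sigma(\mathrm{Fr}_v;\alpha_v)\in A_P.$$
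Its leading form is $(\lambda_is_{w_i}+\lambda_i's_{w_i'})^m$, where $i$ is the type of $v$. So $d_v$ is non-zero, and $d_v\notin y$ by our choice of indices.

All the Selmer modules are torsion over $A$, since at the prime $\mathfrak s$ their fibres agree with those of level $P$. By Proposition 5.4.1 and Lemma 5.2.2, $\vartheta_H$ is isolated at $x$, and $\vartheta_G$ is isolated at $\mathfrak s$ and at $y$. Hence $\Phi$ is defined, and it is regular at both $\mathfrak s$ and $y$.

By Proposition 8.2.2, there is an $f\in X_G$ of level $P$ with $e_H\mathrm{res}\,f\ne0$ at $x$. Lift it to $\tilde f\in\mathcal M_{G,A}$. Lemma 8.2.1 gives
$$\Phi(\tilde f)\equiv\prod_{v\in Q}\frac{P_\omega(\mathrm{Fr}_v;\alpha_v)}{P'_\rho(\mathrm{Fr}_v;\alpha_v)\,d_v}\cdot e_H\mathrm{res}\,f\pmod{\mathfrak s}.$$
The factors $P_\omega$ and $P'_\rho$ are units. Let $y_1\supset\mathfrak s$ be the prime defined by an irreducible factor of some $d_v$. Then $\Phi$ is not regular at $y_1$. Since $A$ is normal, $\Phi$ has a pole along a height-one prime $z\subset y_1$.

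We check that $z$ satisfies the hypotheses of Proposition 7.1.1(2).

- It contains no $s_v$ with $v\in Q$. Otherwise $z\subset\mathfrak s$, where $\Phi$ is regular.
- It contains no $s_w$ with $w\in P$. Indeed, $\lambda_is_{w_i}+\lambda_i's_{w_i'}$ divides the leading form of every non-zero element of $y_1/\mathfrak s$.
- It lies outside the supports for the adjoint modules. These modules are killed by a non-zero function of the variables labelled $\sigma$, and such a function is not in $y_1$ for the same reason.
- It lies outside the support of $\mathcal S(V)$. Otherwise $z=(\Theta)\subset y$, where $\Phi$ is regular.

By Theorem 8.1.1, $\Phi$ is regular at $z$. This contradiction proves Theorem A. ∎

### 10.2. Proof of Theorem B

If $V$ is critical, each Hodge–Tate weight satisfies $|h-w/2|\ge(|w+1|+1)/2$. So interlacing forces $b'-b>|w+1|$, and part 1 follows from Theorem A.

For part 2, we may assume $a>b$. The symmetric powers are automorphic by [NT2], and strongly irreducible because the forms are not CM. They interlace because $a+b$ is odd.

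For part 3, take $\rho_1=V_f\otimes V_g$. It has distinct Hodge–Tate weights, and it is strongly irreducible by Goursat's lemma. It is automorphic by Ramakrishnan's transfer from $\mathrm{GL}_2\times\mathrm{GL}_2$ to $\mathrm{GL}_4$ [Ra]. It interlaces $V_h$, since $k_g-k_f<k_h-1$.

For part 4, restrict to the real quadratic field. The Asai representation becomes a twist of the tensor product of the representations attached to the form and its conjugate. The same reasoning applies to this product, and we take $\rho_2$ trivial. ∎
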